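\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ak}{\mathfrak a}
\newcommand{\gk}{\mathfrak g}
\newcommand{\mk}{\mathfrak m}
\newcommand{\nk}{\mathfrak n}
\newcommand{\tk}{\mathfrak t}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ps}{\mathscr P}
\newcommand{\Os}{\mathscr O}
\newcommand{\el}{\mathrm{ell}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spr}{sp}

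\begin{document}

\title[Invariant harmonic analysis on $L^p$ Schwartz spaces]{Invariant Harmonic Analysis on $L^p$ Schwartz Spaces and Endoscopic Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Trombi determined the invariant Fourier transforms and the orbital integrals of $K$-finite $L^p$ Schwartz functions on semisimple Lie groups of real rank one. We solve both problems in arbitrary rank and without $K$-finiteness, for all $0<p\le 2$ and for the Schwartz algebra of rapidly decreasing functions. The resulting invariant Paley--Wiener theorem holds for every connected reductive group over a local field of characteristic zero, and it computes the cocentre of each of these algebras. We also prove that endoscopic transfer preserves all of these spaces, and we give an invariant Paley--Wiener theorem with exact convex supports for real groups. The main step is to replace a function, without changing its orbital integrals or weakening its decay, by one supported where the Cartan and Newton projections are a bounded distance apart.
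\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

An invariant Paley--Wiener theorem says which functions of a representation $\pi$ have the form $\tr\pi(f)$, for $f$ in a given space of functions on a reductive group. It allows a function in the trace formula to be prescribed spectrally. Such theorems are known at the two ends of the natural range of function spaces: for compactly supported smooth functions \cite{BDK,CD,Bou}, and for Harish-Chandra's Schwartz space \cite{Ar2}. Global applications call for the spaces in between. The trace formula extends to functions with integrable derivatives \cite{FLM,FL}, and the archimedean multipliers used to isolate the cuspidal spectrum act on rapidly decreasing functions \cite{BLZZ}.

Let $F$ be a local field of characteristic zero and let $G$ be a connected reductive group over $F$, which we identify with its group of $F$-points. By restriction of scalars, we take $F=\RR$ in the archimedean case. Let $K$, $\ak_0$, $W$, and $\rho$ have their usual meanings, and let $\mu:G\to\ak_0$ be the Cartan projection. For $0<p\le2$, the $L^p$ Schwartz space $\Cc^p(G)$ consists of the smooth functions which, with all their left and right derivatives, are
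\[
O\big(e^{-(2/p)\rho(\mu(g))}(1+|\mu(g)|)^{-N}\big)
\]
for every $N$. For $p$-adic groups, the condition on derivatives is replaced by bi-invariance under a compact open subgroup. Thus $\Cc(G)=\Cc^2(G)$ is Harish-Chandra's Schwartz space. We write $\Cc^0(G)$ for the Schwartz algebra of rapidly decreasing functions, which is defined by the bounds $O(e^{-N|\mu(g)|})$.

\begin{question}\label{question}
Let $0\le p<2$. Which functions are invariant Fourier transforms, and which are orbital integrals, of elements of $\Cc^p(G)$?
\end{question}

For bi-$K$-invariant functions on a real group and $p>0$, the transforms were determined by Trombi--Varadarajan \cite{TV}. Trombi \cite{Tr} answered both parts of Question~\ref{question} for $p>0$ when $G$ is semisimple of real rank one and the functions have finitely many $K$-types. For $p=0$, Delorme \cite{Dl} treated $K$-finite functions on real groups (see \cite[Theorem 2.4.1]{Luo}). The problem for the full algebra $\Cc^0(G)$ arises in the work of Luo--Ng\^o on the Braverman--Kazhdan programme \cite{LN}. Luo remarks that the trace Paley--Wiener theorem needed there seems to be known only for $\mathrm{SL}_2$, and in its absence he defines the archimedean cocentre spectrally \cite[\S1.2, \S2.4]{Luo}.

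To state the answer, let $T_\el(M)$ be Arthur's set of elliptic tempered virtual characters of a Levi subgroup $M$. The invariant Fourier transform of $f$ sends $\tau\in T_\el(M)$ to the value at $f$ of the character induced from $\tau$. For $p>0$, put
\[
Y_p=(2/p-1)\conv(W\rho)\subseteq\ak_0^*.
\]
Let $\Ps^p(G)$ be the space of functions $\varphi$ on $\coprod_MT_\el(M)$ that are $W$-invariant and equivariant for scalars of modulus one, and that have the following properties. Each function $\lambda\mapsto\varphi(\tau_\lambda)$ extends continuously to the tube $\operatorname{Re}\lambda\in Y_p\cap\ak_M^*$. The extension is holomorphic inside the tube in the directions spanned by its base, and it satisfies Schwartz estimates uniformly on the tube. If $F=\RR$, the estimates include rapid decay in the discrete parameter of $\tau$. If $F$ is non-archimedean, $\varphi$ is supported on finitely many components. To define $\Ps^0(G)$, we ask for entire functions, with estimates that are uniform for $\operatorname{Re}\lambda$ in compact sets. The seminorms are written out in \S\ref{sec:spectral}.

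Let $f_G$ denote the normalised orbital integral of $f$, and give $\Ic^p(G)=\{f_G:f\in\Cc^p(G)\}$ the quotient topology. The principal theorem of the paper is the following.

\begin{theorem}\label{thm:PW}
Let $0\le p\le2$. The invariant Fourier transform induces an isomorphism of topological vector spaces
\[
\Ic^p(G)\longrightarrow\Ps^p(G).
\]
The kernel of $\Cc^p(G)\to\Ic^p(G)$ is the closed span of the functions $h-h^x$, where $h\in C_c^\infty(G)$ and $h^x$ is a conjugate of $h$.
\end{theorem}

Thus $\Ps^p(G)$ is the Hausdorff cocentre of $\Cc^p(G)$. For $p=2$, the description of the image is Arthur's theorem \cite{Ar2}, and for $p$-adic groups the cocentre of $\Cc(G)$ is also computed in \cite{Sol}. The new range is $0\le p<2$.

The orbital integrals are described by means of the Newton (or Jordan) projection $\nu(g)=\lim_n\mu(g^n)/n$. For $\mathrm{GL}_n$, the vector $\mu(g)$ lists the logarithms of the singular values of $g$, and $\nu(g)$ lists those of the moduli of its eigenvalues.

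\begin{theorem}\label{thm:orbital}
Let $F=\RR$ and $0<p\le2$. A class function $\phi$ on the strongly regular elements of $G$ lies in $\Ic^p(G)$ if and only if it satisfies Harish-Chandra's smoothness and jump conditions and
\[
\sup_{t}\,|\partial\phi(t)|\,e^{(2/p-1)\rho(\nu(t))}(1+|\nu(t)|)^N<\infty
\]
for every maximal torus $T$, every invariant differential operator $\partial$ on $T$, and every $N$. The supremum is over the strongly regular elements of $T$. The same holds for $p=0$ with the weights $e^{N|\nu(t)|}$.
\end{theorem}

This extends Bouaziz's description of the orbital integrals of test functions \cite{Bou}. For stable orbital integrals and $p=2$, such a description is due to Shelstad \cite{Sh1}.

Our method has two further consequences.

\begin{theorem}\label{thm:transfer}
Let $H$ be an endoscopic group of $G$, equipped with an $L$-embedding ${}^LH\to{}^LG$ that is bounded on the Weil group. Let $0\le p\le2$. Every $f\in\Cc^p(G)$ has a Langlands--Shelstad transfer in $\Cc^p(H)$.
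\end{theorem}

\begin{theorem}\label{thm:support}
Let $F=\RR$, and let $C\subseteq\ak_0$ be a compact convex $W$-invariant set with non-empty interior. The invariant Fourier transforms of the smooth functions supported in $K\exp(C)K$ are exactly those $\varphi\in\Ps^2(G)$ for which every function $\lambda\mapsto\varphi(\tau_\lambda)$ is the Laplace transform of a function supported in $C\cap\ak_M$.
\end{theorem}

For real groups and $p=2$, Theorem~\ref{thm:transfer} is due to Shelstad \cite{Sh2}. For $K$-finite functions and a ball $C$, Theorem~\ref{thm:support} is due to Clozel--Delorme \cite{CD}.

Like Anker's proof of the Trombi--Varadarajan theorem \cite{An}, the proof of Theorem~\ref{thm:PW} starts from the compactly supported case and proceeds by estimates and density. Sunohara \cite{Sun} obtained stable spectral density for $\Cc(G)$ by approximation with test functions, and we find the kernel in a similar way. The difficulty is that $f$ is not determined by its transform, so there is no inversion formula to estimate. One would like to cut $f$ into pieces with class functions of $\nu$, but the derivatives of such functions can grow exponentially in $|\mu-\nu|$. We show in Theorem~\ref{thm:thin} that $f$ can be replaced by a function supported where $\mu-\nu$ is bounded. On that set the cutoffs are bounded multipliers, and the pieces can be built by induction from Levi subgroups. This is a quantitative form, valid also for real groups, of He's Newton decomposition of the cocentre of a $p$-adic group \cite{He1,He2}.

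Section~\ref{sec:notation} introduces a family of weighted spaces containing all the $\Cc^p(G)$. Section~\ref{sec:invariant} states the known results that we use and proves that the transforms are continuous. Theorems~\ref{thm:PW} and~\ref{thm:orbital} are proved in Section~\ref{sec:PW}, Theorem~\ref{thm:transfer} in Section~\ref{sec:transfer}, and Theorem~\ref{thm:support} in Section~\ref{sec:support}.

\section{Notation and conventions}\label{sec:notation}

Fix a minimal parabolic subgroup $P_0=M_0N_0$, with split component $A_0$, and a maximal compact subgroup $K$ in good position relative to $M_0$. Levi subgroups are assumed to contain $M_0$. For a Levi subgroup $M$, we have the split centre $A_M$ and the homomorphism $H_M:M\to\ak_M$ given by $\chi(H_M(m))=\log|\chi(m)|$. Its image is denoted by $\ak_{M,F}$. We give $\ak_0=\ak_{M_0}$ a $W$-invariant Euclidean norm.

For $X\in\ak_0$, let $X^+$ be its dominant conjugate and $X_M$ its projection to $\ak_M$. Write $X\preceq X'$ if $X\in\conv(WX')$. Since $X_M$ is the average of $X$ over the Weyl group of $M$, we have $X_M\preceq X$.

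\subsection{Cartan and Newton projections}
If $g\in KmK$ with $m\in M_0$, then $\mu(g)=H_{M_0}(m)^+$. We use the standard inequalities
\begin{equation}\label{eq:cartan}
\mu(gg')\preceq\mu(g)+\mu(g'),\qquad|\mu(xgy)-\mu(g)|\le|\mu(x)|+|\mu(y)|.
\end{equation}
(See \cite{Ben,BT,Kas}.) If $r$ is an algebraic representation of $G$ over $F$, the Cartan decomposition shows that $\log\|r(g)\|=\max_\chi\chi(\mu(g))+O(1)$, where $\chi$ runs over the $A_0$-weights of $r$.

For a simple root $\alpha$, let $P_\alpha=M_\alpha N_\alpha$ be the maximal standard parabolic subgroup for which $\alpha$ occurs in $\nk_\alpha$. Let $r_\alpha$ be the subrepresentation of $\bigwedge\gk$ generated by the top exterior power of $\nk_\alpha$. Its highest weight $\varpi_\alpha$ is a positive multiple of the fundamental weight attached to $\alpha$. The forms $\varpi_\alpha$ and the projection to $\ak_G$ are coordinates on $\ak_0$. Hence the limit $\nu(g)$ exists, and the spectral radius of $r(g)$ is given by $\log\spr r(g)=\max_\chi\chi(\nu(g))$. In particular,
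\begin{equation}\label{eq:newton}
\varpi_\alpha(\nu(g))=\log\spr r_\alpha(g),\qquad\nu(g)_G=H_G(g),\qquad\nu(g)\preceq\mu(g).
\end{equation}
So $\nu$ is continuous and constant on stable conjugacy classes.

For a standard parabolic subgroup $P=MN$, we write $\mu^M$, $\nu^M$, and $\rho^M$ for the corresponding objects of $M$. Let $m\in M$ and $n\in N$. Since $m$ is a limit of conjugates of $mn$, we have
\begin{equation}\label{eq:levi}
\mu(m)=\mu^M(m)^+,\qquad\nu(mn)=\nu(m)=\nu^M(m)^+,\qquad H_M(m)\preceq\nu(m).
\end{equation}
If $m$ lies in an elliptic maximal torus of $M$, then $\nu^M(m)=H_M(m)$.

For $R>0$, define the closed set
\[
G[R]=\{g\in G:|\mu(g)-\nu(g)|\le R\}.
\]
The map $X\mapsto X^+$ does not increase distances, so $M[R]\subseteq G[R]$. A maximal torus is compact modulo a split torus, so it lies in some $G[R]$.

\subsection{Weighted Schwartz spaces}
A \emph{scale} for $G$ is a sequence $w=(w_N)_{N\ge0}$ of continuous functions $\ak_0\to[1,\infty)$ such that
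\begin{enumerate}
\item[(W1)] $w_N(X+X')\le w_N(X)w_N(X')$;
\item[(W2)] $w_N(X)\le w_N(X')$ if $X\preceq X'$;
\item[(W3)] $(1+|X|)w_N(X)\le w_{N+1}(X)$.
\end{enumerate}
A scale is $W$-invariant, and it is also a scale for every standard Levi subgroup.

If $F=\RR$, let $\Cc_w(G)$ be the Fr\'echet space of smooth functions for which the seminorms
\begin{equation}\label{eq:sup}
\sup_{g\in G}|ufv(g)|\,e^{\rho(\mu(g))}w_N(\mu(g))
\end{equation}
are finite. Here $u,v\in U(\gk_\CC)$ act by left and right differentiation. If $F$ is non-archimedean, we take $u=v=1$. We obtain a Fr\'echet space of $J$-bi-invariant functions for each compact open subgroup $J$, and $\Cc_w(G)$ is the strict inductive limit of these spaces. A bounded subset is then bi-invariant under a single $J$. The spaces $\Cc^p(G)$ with $p>0$, and $\Cc^0(G)$, correspond respectively to the scales
\begin{equation}\label{eq:scales}
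w_N(X)=e^{(2/p-1)\rho(X^+)}(1+|X|)^N,\qquad w_N(X)=e^{N|X|}.
\end{equation}
From now on, $w$ is an arbitrary scale.

Fix a compact symmetric $K$-bi-invariant neighbourhood $U$ of $1$. For a closed set $Z\subseteq G$, let $\omega_Z$ be the convolution of $1_{UZU}$ on both sides with a fixed test function of integral one supported in $U$. Then $\omega_Z=1$ on $Z$ and $\supp\omega_Z\subseteq U^2ZU^2$. Each derivative $u\omega_Zv$ is bounded independently of $Z$. For non-archimedean $F$, the $\omega_Z$ are bounded and bi-invariant under a fixed $J$. Taking $Z=\{|\mu|\le n\}$ and using (W3), we see that $C_c^\infty(G)$ is dense in $\Cc_w(G)$.

\begin{lemma}\label{lem:L1}
The seminorms
\begin{equation}\label{eq:L1}
\int_G|ufv(g)|\,e^{-\rho(\mu(g))}w_N(\mu(g))\,dg
\end{equation}
define the same topology as \eqref{eq:sup}. For non-archimedean $F$, this is meant for each fixed $J$.
\end{lemma}

\begin{proof}
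For dominant $X$, the set where $|\mu(g)-X|\le1$ has volume $O(e^{2\rho(X)})$. By (W3), the seminorms \eqref{eq:sup} therefore dominate \eqref{eq:L1}. Conversely, there is a finite set of pairs $(u,v)$ such that
\[
|f(g)|\ll\sum_{u,v}\int_{U\times U}|ufv(xgy)|\,dx\,dy.
\]
This is Sobolev's inequality if $F=\RR$, and it follows from $J$-bi-invariance otherwise. The image of the measure on $U\times U$ under $(x,y)\mapsto xgy$ has density at most $\vol(U^2\cap gU^2g^{-1})\ll e^{-2\rho(\mu(g))}$. On $UgU$ we have $\mu=\mu(g)+O(1)$. Applying this to the derivatives of $f$ and using (W1), we obtain the reverse domination.
\end{proof}

\subsection{Bounded sets}
Our estimates will be expressed in terms of bounded sets. We use two elementary properties of a metrisable locally convex space.
\begin{enumerate}
\item[(B1)] Every element of the closure of a subspace $V_0$ has the form $\sum_n2^{-n}v_n$, where $(v_n)$ is a bounded sequence in $V_0$.
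\item[(B2)] If $v_n\to0$, then $(t_nv_n)$ is bounded for some sequence of scalars $t_n\to\infty$.
\end{enumerate}
In the non-archimedean case they will be applied inside one step of an inductive limit.

\begin{lemma}\label{lem:baire}
Let $V$ be a Fr\'echet space. Suppose that $V$ is the union of the images of countably many continuous linear maps $V_n\to V$, where the $V_n$ are nuclear Fr\'echet spaces. Then there is an $n$ such that every bounded subset of $V$ lies in the image of a bounded subset of $V_n$.
\end{lemma}

\begin{proof}
By Baire's theorem and the open mapping theorem, some $V_n\to V$ is an open surjection. Thus $V$ is nuclear, and its bounded subsets are relatively compact. Compact sets lift along surjections of Fr\'echet spaces.
\end{proof}

\section{Invariant Harmonic Analysis}\label{sec:invariant}

\subsection{Orbital integrals}
For $f\in\Cc(G)$ and strongly regular $\gamma\in G$, put
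\[
f_G(\gamma)=|D^G(\gamma)|^{1/2}\int_{G_\gamma\backslash G}f(x^{-1}\gamma x)\,dx,
\]
where $D^G$ is the Weyl discriminant. Let $f^G(\gamma)$ be the sum of $f_G$ over the conjugacy classes in the stable class of $\gamma$. We call $f_1$ and $f_2$ \emph{equivalent}, and write $f_1\sim f_2$, if they have the same orbital integrals. We call them \emph{stably equivalent} if $f_1^G=f_2^G$. For $P=MN$, the constant term
\[
f^{(P)}(m)=\delta_P(m)^{1/2}\int_N\int_Kf(k^{-1}mnk)\,dk\,dn
\]
lies in $\Cc(M)$. With the usual compatible measures,
\begin{equation}\label{eq:descent}
(f^{(P)})_M(\gamma)=f_G(\gamma),\qquad(f^{(P)})^M(\gamma)=f^G(\gamma)
\end{equation}
for strongly $G$-regular $\gamma\in M$.

When $F=\RR$, let $\Os_w(G)$ be the space of class functions $\phi$ on the strongly regular set with the following properties.
\begin{enumerate}
\item[(O1)] On each set where $\nu$ is bounded, $\phi$ agrees with the orbital integral of a test function.
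\item[(O2)] The seminorms $\sup_t|\partial\phi(t)|w_N(\nu(t))$ are finite, where $T$, $\partial$, and $t$ are as in Theorem~\ref{thm:orbital}.
\end{enumerate}
These seminorms make $\Os_w(G)$ a metrisable space. By \cite[Th\'eor\`eme 3.2.1]{Bou}, (O1) is equivalent to the conditions $I_1$--$I_3$ of that paper, which are the smoothness and jump conditions meant in Theorem~\ref{thm:orbital}. We write $\Os^{[r]}(G)$ for the subspace of functions that vanish where $|\nu|>r$. Neither this space nor its topology depends on $w$.

\subsection{Spectral spaces}\label{sec:spectral}
The sets $T_\el(M)$ are defined in \cite{Ar1}. They are stable under multiplication by scalars of modulus one and under the twists $\tau\mapsto\tau_\lambda$ by $e^{\lambda(H_M)}$, for $\lambda\in i\ak_M^*$. We call an orbit for these two operations a component. The group $W$ acts on $\coprod_MT_\el(M)$. Each $\tau$ has a character $\Theta_\tau$ and a unitary central character $\zeta_\tau$. When $F=\RR$, we write $|\tau|$ for the norm of its infinitesimal character.

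It is convenient to take a Euclidean Fourier transform in $\lambda$. For $f\in\Cc(G)$, $\tau\in T_\el(M)$, and $X\in\ak_{M,F}$, define $\hat f(\tau,X)$ by
\[
\Theta_{\tau_\lambda}(f^{(P)})=\int_{\ak_{M,F}}\hat f(\tau,X)e^{\lambda(X)}\,dX.
\]
Equivalently, for $\theta\in C_c^\infty(\ak_M)$ we have
\[
\int_{\ak_{M,F}}\theta(X)\hat f(\tau,X)\,dX=\Theta_\tau\big((\theta\circ H_M)f^{(P)}\big).
\]
By transitivity of constant terms, the transform of $f^{(P)}$ is the restriction of $\hat f$ to the Levi subgroups of $M$. The last formula and \eqref{eq:levi} also give the following support property.
\begin{enumerate}
\item[(S)] If $\hat f(\tau,\cdot)$ is not identically zero on an open set $V\subseteq\ak_M$, then there are $X\in V$ and $g\in G$ with $f(g)\ne0$ and $X\preceq\nu(g)$.
\end{enumerate}

Let $\Ps_w(G)$ be the space of functions $\varphi(\tau,X)$ that satisfy
\[
\varphi(c\tau_\lambda,X)=ce^{\lambda(X)}\varphi(\tau,X),\qquad\varphi(s\tau,sX)=\varphi(\tau,X)\qquad(|c|=1,\ \lambda\in i\ak_M^*,\ s\in W)
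\]
and the following conditions. If $F=\RR$, then $\varphi$ is smooth in $X$ and the seminorms
\[
\sup_{\tau,X}|\partial_X\varphi(\tau,X)|(1+|\tau|)^Nw_N(X)
\]
are finite. Here $\partial_X$ is a constant coefficient operator on $\ak_M$, and $\tau$ runs over the elements of $T_\el(M)$ whose central character is trivial on $\exp\ak_M$. If $F$ is non-archimedean, then $\varphi$ is supported on finitely many components and the seminorms $\sup|\varphi(\tau,X)|w_N(X)$ are finite. In this case we take the strict inductive limit over finite sets of components.

Let $PW^r(G)$ be the closed subspace of functions that vanish for $|X|>r$, and let $PW(G)=\bigcup_rPW^r(G)$. These do not depend on $w$. Multiplying by radial cutoffs $\theta(X/n)$ and using (W3), we see that $PW(G)$ is dense in $\Ps_w(G)$.

For the scales \eqref{eq:scales}, $\Ps_w(G)$ is the space $\Ps^p(G)$ of the introduction. Indeed, $Y_p\cap\ak_M^*$ is the projection of $Y_p$, so
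\[
\max_{\Lambda\in Y_p\cap\ak_M^*}\Lambda(X)=(2/p-1)\rho(X^+),\qquad X\in\ak_M.
\]
The conditions on $\varphi$ thus say that the functions $e^{\Lambda(X)}\varphi(\tau,X)$, for $\Lambda\in Y_p\cap\ak_M^*$, satisfy Schwartz estimates uniformly. By Euclidean Fourier inversion and Cauchy's theorem, this is the condition on the tube. The case $p=0$ is the same, with balls in place of $Y_p$.

\begin{example}
Let $G=\mathrm{SL}_2(\RR)$, and identify $\ak_{0,\CC}^*$ with $\CC$ so that $\rho=1$. Up to scalars, $T_\el(G)$ consists of the discrete series characters and the difference of the two limits of discrete series, so it is indexed by $\ZZ$. The set $T_\el(M_0)$ has two components. For $0<p<2$, an element of $\Ps^p(G)$ therefore consists of a rapidly decreasing sequence on $\ZZ$ and two even holomorphic Schwartz functions on the strip $|\operatorname{Re}\lambda|\le2/p-1$. No relations are imposed at the reducibility points in the strip.
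\end{example}

\subsection{Known results}
The next theorem collects the results on which Theorems~\ref{thm:PW} and~\ref{thm:orbital} depend.

\begin{theorem}\label{thm:known}\leavevmode
\begin{enumerate}
\item Regular orbital integrals are tempered distributions, and $f_G=0$ implies $\hat f=0$ for $f\in\Cc(G)$. For the scale $w_N=(1+|X|)^N$, the map $f\mapsto\hat f$ is continuous from $\Cc(G)$ to $\Ps_w(G)$. If $F=\RR$, the seminorms \textup{(O2)} of $f_G$ for this scale are continuous on $\Cc(G)$.
\item The map $f\mapsto\hat f$ sends $C_c^\infty(G)$ onto $PW(G)$.
\item For $f\in C_c^\infty(G)$, the following are equivalent: $\hat f=0$; $f_G=0$; $f$ lies in the closed span of the functions $h-h^x$ in $C_c^\infty(G)$.
\item If $F=\RR$, then $\Os^{[r]}(G)$ is a Fr\'echet space and consists of orbital integrals of test functions.
\end{enumerate}
\end{theorem}

Part (1) is due to Harish-Chandra; see \cite{HC1} and \cite{Ar2}. Part (2) is proved in \cite{BDK,Ar1} for $p$-adic groups, and in \cite{Bou} and \cite[Ch.~IV]{MW} for real groups. Part (3) is in \cite{Kaz,HC2} and \cite{Bou,MW}, and part (4) is in \cite[\S3]{Bou}. A uniform account of the spectral statements, including the passage from $\lambda$ to $X$, is given in \cite[\S3]{Sun}.

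\begin{lemma}\label{lem:compactlift}
Every bounded subset of $PW^r(G)$ is contained in the set of transforms of a bounded subset of $C_c^\infty(G)$. If $F=\RR$, the same is true for $\Os^{[r]}(G)$ and orbital integrals.
\end{lemma}

\begin{proof}
If $F$ is non-archimedean, a bounded subset of $PW^r(G)$ spans a finite-dimensional space, and we use Theorem~\ref{thm:known}(2). If $F=\RR$, let $V_n$ be the space of smooth functions supported in $\{|\mu|\le n\}$ whose image lies in $PW^r(G)$, respectively $\Os^{[r]}(G)$. By Theorem~\ref{thm:known}, Lemma~\ref{lem:baire} applies.
\end{proof}

\subsection{Continuity of the transforms}

\begin{proposition}\label{prop:continuity}
The map $f\mapsto\hat f$ is continuous from $\Cc_w(G)$ to $\Ps_w(G)$. If $F=\RR$, the map $f\mapsto f_G$ is continuous from $\Cc_w(G)$ to $\Os_w(G)$.
\end{proposition}

\begin{proof}
Since $\Cc_w(G)$ is bornological, it is enough to show that a bounded set $B$ has bounded image. Fix $N$. For $t>0$, let $Z_t=\{g:w_N(\nu(g))\ge t\}$. By \eqref{eq:cartan}, \eqref{eq:newton}, (W1), and (W2), we have $w_N(\mu(g))\gg t$ on the support of $\omega_{Z_t}$. By (W3), the functions $t\,\omega_{Z_t}f$, for $t>0$ and $f\in B$, form a bounded subset of $\Cc(G)$.

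The function $f-\omega_{Z_t}f$ vanishes on $Z_t$. Hence $f$ and $\omega_{Z_t}f$ have the same orbital integrals on $Z_t$. By (S) and (W2), their transforms agree on the open set where $w_N(X)>t$. Taking $t=w_N(X)/2$, or $t=w_N(\nu(\gamma))/2$, and applying Theorem~\ref{thm:known}(1), we get the required bounds at $X$, or at $\gamma$. In the non-archimedean case only finitely many components occur, because $B$ is bounded in $\Cc(G)$. Finally, the conditions $I_1$--$I_3$ are preserved under convergence in the seminorms (O2). So $f_G$ satisfies (O1), by the density of $C_c^\infty(G)$.
\end{proof}

\section{Invariant Paley--Wiener Theorems}\label{sec:PW}

We call a set of test functions \emph{thin} if it is bounded in $\Cc_w(G)$ and all its elements are supported in a single set $G[R]$. A finite sum of thin sets is thin. We say that a set $B$ is equivalent, or stably equivalent, to a thin set if there is one thin set containing a function equivalent, or stably equivalent, to each element of $B$. Theorems~\ref{thm:PW} and~\ref{thm:orbital} will follow from the next statement.

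\begin{theorem}\label{thm:thin}
Let $B\subseteq C_c^\infty(G)$. Suppose that $\{\hat f:f\in B\}$ is bounded in $\Ps_w(G)$, or that $F=\RR$ and $\{f_G:f\in B\}$ is bounded in $\Os_w(G)$. Then $B$ is equivalent to a thin set.
\end{theorem}

\subsection{Invariant cutoffs}
Let $n=\dim r_\alpha$ and $c_{\alpha,j}(g)=\tr\bigwedge^jr_\alpha(g)$ for $1\le j\le n$. The usual bounds for the roots of a polynomial give
\begin{equation}\label{eq:roots}
\spr r_\alpha(g)\asymp\max_j|c_{\alpha,j}(g)|^{1/j},
\end{equation}
with equality if $F$ is non-archimedean. In that case we put $\eta=\nu$. If $F=\RR$, we define $\eta:G\to\ak_0$ by
\[
\eta(g)_G=H_G(g),\qquad\varpi_\alpha(\eta(g))=\frac1{2\,n!}\log S_\alpha(g),\qquad S_\alpha=\sum_{j=1}^nc_{\alpha,j}^{\,2\,n!/j}.
\]
In both cases $\eta$ is smooth and constant on stable classes, and $\eta-\nu$ is bounded. By a \emph{cutoff} we mean a function $\psi\circ\eta$, where $\psi$ is a smooth function on $\ak_0$ that is bounded together with each of its derivatives.

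\begin{lemma}\label{lem:cutoff}
Let $R>0$. If $F=\RR$, each derivative $u\chi v$ of a cutoff $\chi$ is bounded on $G[R]$. If $F$ is non-archimedean, there is a compact open subgroup $J$ such that $\nu(kgk')=\nu(g)$ for all $g\in G[R]$ and $k,k'\in J$. Consequently, the product of a cutoff and a thin set is thin.
\end{lemma}

\begin{proof}
On $G[R]$ we have $\|r_\alpha(g)\|\ll\spr r_\alpha(g)$. Let $F=\RR$. Each derivative of $c_{\alpha,j}$ is a matrix coefficient of $\bigwedge^jr_\alpha$, so it is $O((\spr r_\alpha(g))^j)$ on $G[R]$. By \eqref{eq:roots}, each derivative of $S_\alpha$ is $O(S_\alpha)$ there. Hence the derivatives of $\log S_\alpha$ of positive order are bounded on $G[R]$. The same is true of the homomorphism $H_G$, and the first assertion follows from the chain rule.

If $F$ is non-archimedean, then
\[
c_{\alpha,j}(kgk')-c_{\alpha,j}(g)=\tr\Big(\big(\textstyle\bigwedge^jr_\alpha(k'k)-1\big)\bigwedge^jr_\alpha(g)\Big).
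\]
For small $J$, the right side has absolute value less than $(\spr r_\alpha(g))^j$ for all $g\in G[R]$. The maximum in \eqref{eq:roots} is therefore the same for $kgk'$ and $g$.
\end{proof}

\subsection{Lifting from a maximal Levi subgroup}\label{sec:lifting}
Fix a simple root $\alpha$ and write $P=MN$ for $P_\alpha$. Let $\bar P=M\bar N$ be the opposite parabolic subgroup. Define the open sets
\[
M^+=\{m\in M:\alpha(\nu^M(m))>0\},\qquad G^+=\{g\in G:\alpha(\nu(g))>0\}.
\]
For $m\in M^+$, the vector $\nu^M(m)$ is dominant for $G$, so it equals $\nu(m)$. Every root in $\nk$ is at least $\alpha$ on the dominant chamber. Thus the operator
\[
A(m)=\Ad(m^{-1})|_{\nk}\oplus\Ad(m)|_{\bar\nk}
\]
has spectral radius less than one. Put $D^G_M(m)=\det(1-\Ad(m)|_{\gk/\mk})$. Then
\begin{equation}\label{eq:disc}
|D^G_M(m)|=\delta_P(m)\,|\det(1-A(m))|\ne0.
\end{equation}

\begin{lemma}\label{lem:classes}
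Every strongly regular element of $G^+$ is conjugate to an element of $M^+$. If $m,m'\in M^+$ and $xmx^{-1}=m'$ with $x\in G(\bar F)$, then $x\in M(\bar F)$.
\end{lemma}

\begin{proof}
After conjugation, a strongly regular $\gamma$ is elliptic in a Levi subgroup $L$, and $H_L(\gamma)$ is dominant and hence equal to $\nu(\gamma)$. The roots of $L$ vanish on this vector. If $\gamma\in G^+$, it follows that $L\subseteq M$ and $\gamma\in M^+$.

For $m\in M^+$, the operator $r_\alpha(m)$ has a unique eigenvalue of greatest absolute value. This eigenvalue is simple, and its eigenline is the top exterior power of $\nk$. The same holds for $m'$. So $x$ preserves this line and lies in $P(\bar F)$. The same argument for $m^{-1}$ and $\bar\nk$ shows that $x\in\bar P(\bar F)$.
\end{proof}

By \eqref{eq:disc}, the map $\Psi:G\times M^+\to G^+$ given by $\Psi(x,m)=xmx^{-1}$ is a submersion. Let $\beta\in C_c^\infty(G)$ have integral one. For $h\in C_c^\infty(M^+)$, define $Eh\in C_c^\infty(G^+)$ by
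\[
Eh(g)\,dg=\Psi_*\big(\beta(x)|D^G_M(m)|^{1/2}h(m)\,dx\,dm\big).
\]
For every bounded measurable class function $\Theta$ we have $\int_G\Theta\,Eh=\int_M\Theta|D^G_M|^{1/2}h$. By Lemma~\ref{lem:classes}, inclusion gives a bijection from the strongly $G$-regular classes of $M^+$ to the strongly regular classes of $G^+$. It preserves centralisers and stable conjugacy. The Weyl integration formulas for $G$ and $M$ now give
\begin{equation}\label{eq:liftorbital}
(Eh)_G(\gamma)=h_M(\gamma),\qquad(Eh)^G(\gamma)=h^M(\gamma)
\end{equation}
for strongly $G$-regular $\gamma\in M^+$.

Put $M[R,T]=\{m\in M[R]:\alpha(\nu^M(m))\ge T\}$. The non-archimedean part of the next proof adapts a conjugation argument of Deligne and Casselman \cite{Dg,Cas}.

\begin{proposition}\label{prop:lift}
Let $R>0$. If $F$ is non-archimedean, fix also a compact open subgroup $J_0$ of $M$, and consider only $J_0$-bi-invariant functions on $M$. Then $T>0$ and $\beta$ can be chosen so that $E$ maps every thin set of functions supported in $M[R,T]$ to a thin set of functions on $G$.
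\end{proposition}

\begin{proof}
On $M[R,T]$ we have $\alpha(\mu^M(m))\ge T-|\alpha|R$. We take $T$ so large that this is positive. Then $\mu(m)=\mu^M(m)$ and $\|A(m)\|\ll e^{-\alpha(\mu(m))}$, so we may also assume that $\|A(m)\|\le1/2$. If $g=\Psi(x,m)$ with $x\in\supp\beta$ and $m\in M[R,T]$, then
\[
\nu(g)=\nu^M(m),\qquad\mu(g)=\mu^M(m)+O(1).
\]
Hence the functions $Eh$ are supported in a single set $G[R']$. We also have $e^{\rho(\mu^M(m))}=e^{\rho^M(\mu^M(m))}\delta_P(m)^{1/2}$, and so
\begin{equation}\label{eq:weights}
e^{-\rho(\mu(g))}w_N(\mu(g))\,\delta_P(m)^{1/2}\ll e^{-\rho^M(\mu^M(m))}w_N(\mu^M(m)).
\end{equation}
By \eqref{eq:disc}, the seminorms \eqref{eq:L1} of $Eh$ with $u=v=1$ are bounded by those of $h$. In view of Lemma~\ref{lem:L1}, it remains to control the smoothness of $Eh$.

Suppose that $F=\RR$. At $(x,m)$, the differential of $\Psi$ sends the left-invariant vector $(Y,Z)\in\gk\oplus\mk$ to the left-invariant vector
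\[
\Ad(x)\big((\Ad(m^{-1})-1)Y+Z\big).
\]
If $Z$ is taken to be right-invariant instead, the image is the right-invariant vector
\[
\Ad(x)\big((1-\Ad(m))Y+Z\big).
\]
Solving with $Y\in\nk\oplus\bar\nk$, we lift each left- or right-invariant vector field $X$ on $G$ to a vector field $\sum_ia_iD_i$ on $G\times M^+$. Here the $D_i$ are left- or right-invariant. The $a_i$ are polynomials in the entries of $\Ad(x^{-1})$, $A(m)$, and $(1-A(m))^{-1}$, because on each of $\nk$ and $\bar\nk$ the inverse of $1-\Ad(m^{\pm1})$ is either $(1-A)^{-1}$ or $-A(1-A)^{-1}$.

Every left or right derivative of $A$ is $O(\|A\|)$. Thus all derivatives of the $a_i$ and of $|\det(1-A)|^{1/2}$ are bounded on $\supp\beta\times M[R,T]$. Since $G$ and $M$ are unimodular, integration by parts gives
\[
X\,\Psi_*(b\,dx\,dm)=\Psi_*\Big(\sum_iD_i(a_ib)\,dx\,dm\Big).
\]
By iteration, $u(Eh)v\,dg$ is a finite sum of measures $\Psi_*(a\,\delta_P^{1/2}\,u'hv'\,dx\,dm)$. In each of them $a$, $u'$, and $v'$ are independent of $h$, and $a$ is supported over $\supp\beta$ and bounded over $M[R,T]$. Now \eqref{eq:weights} bounds all the seminorms \eqref{eq:L1} of $Eh$.

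Suppose that $F$ is non-archimedean. Choose a compact open subgroup with an Iwahori factorisation $J=J_{\bar N}J_MJ_N$ such that $J_M\subseteq J_0$, and let $\beta=1_J/\vol(J)$. Increase $T$ so that $m^{-1}J_Nm\subseteq J_N$ and $mJ_{\bar N}m^{-1}\subseteq J_{\bar N}$ for all $m\in M[R,T]$. Let $D=J_MmJ_M\subseteq M[R,T]$. Then $JmJ=J_{\bar N}DJ_N$. For the Haar measure $\delta_P(m)\,d\bar n\,dm\,dn$, this set has volume $\delta_P(m)\vol(J_{\bar N})\vol(D)\vol(J_N)$.

Conjugation by $J_M$ preserves $D$. So $E(1_D)\,dg$ is a multiple of the image of the product measure under
\[
\Psi:J_{\bar N}J_N\times D\longrightarrow JmJ.
\]
This map is injective by Lemma~\ref{lem:classes}, since $\bar NN\to G/M$ is injective. Its Jacobian is $|D^G_M|$, which has the constant value $\delta_P(m)$ on $D$. Its image therefore has full measure in $JmJ$, and $E(1_D)$ is a multiple of $1_{JmJ}$. Every $h$ is a linear combination of such functions $1_D$, so every $Eh$ is $J$-bi-invariant.
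\end{proof}

\subsection{Classes far from the centre}
We call a subset of $G$ \emph{almost central} if its image under $\nu$ lies within a bounded distance of $\ak_G$.

\begin{proposition}\label{prop:glue}
Let $B\subseteq C_c^\infty(G)$. Suppose that for each simple root $\alpha$, the set $\{f^{(P_\alpha)}:f\in B\}$ is equivalent to a thin set of functions on $M_\alpha$. Then there is a cutoff $\chi$ with almost central support such that $(1-\chi)B$ is equivalent to a thin set. The statement remains true with stable equivalence in both the hypothesis and the conclusion.
\end{proposition}

\begin{proof}
Let $\alpha_1,\dots,\alpha_l$ be the simple roots, and write $P_i=M_iN_i$ for $P_{\alpha_i}$. For $f\in B$, choose $h_i$ in the given thin set, equivalent or stably equivalent to $f^{(P_i)}$. Choose $R$ such that all $h_i$ are supported in $M_i[R]$. If $F$ is non-archimedean, choose for each $i$ a subgroup $J_0\subseteq M_i$ under which all $h_i$ are bi-invariant, and which satisfies Lemma~\ref{lem:cutoff} for $M_i$ and $R$. Then choose $T$ large enough for Proposition~\ref{prop:lift} to apply to every $i$.

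Let $c$ be a bound for the functions $|\alpha_i(\eta-\nu)|$. Take a smooth function $\theta$ on $\RR$ that is $0$ on $(-\infty,T+c]$ and $1$ on $[T+c+1,\infty)$. Define cutoffs by
\[
\chi_i=\theta(\alpha_i(\eta))\prod_{j<i}\big(1-\theta(\alpha_j(\eta))\big),\qquad\chi=\prod_{j=1}^l\big(1-\theta(\alpha_j(\eta))\big).
\]
Then $1-\chi=\sum_i\chi_i$. On $\supp\chi$ we have $0\le\alpha_j(\nu)\le T+2c+1$ for all $j$, so this set is almost central. On $\supp\chi_i$ we have $\alpha_i(\nu)\ge T$.

Let $\chi_i^+$ be the function on $M_i$ that equals $\chi_i$ on $M_i^+$ and vanishes elsewhere. It is supported in the closed subset $\{\alpha_i(\nu^{M_i})\ge T\}$ of $M_i$, which lies in $M_i^+$, so it is smooth. The functions $\chi_i^+h_i$ form a thin set supported in $M_i[R,T]$. For $F=\RR$, this follows from Lemma~\ref{lem:cutoff} and the inclusion $M_i[R]\subseteq G[R]$. For non-archimedean $F$, the function $\chi_i^+$ factors through $\nu^{M_i}$, so $\chi_i^+h_i$ is still $J_0$-bi-invariant.

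By Proposition~\ref{prop:lift}, the functions $E(\chi_i^+h_i)$ form a thin set. Both $E(\chi_i^+h_i)$ and $\chi_if$ are supported where $\alpha_i(\nu)>0$. By Lemma~\ref{lem:classes}, \eqref{eq:descent}, and \eqref{eq:liftorbital}, they are equivalent, respectively stably equivalent. It remains to sum over $i$.
\end{proof}

\subsection{Almost central classes}
Fix a subgroup $\Gamma\subseteq A_G$ that $H_G$ maps isomorphically onto a lattice in $\ak_G$. We call a function $c:\Gamma\to[1,\infty)$ \emph{large} if $w_N(H_G(z))/c(z)$ is bounded for each $N$. Given a large function $c$ and a bounded subset $B_0$ of $C_c^\infty(G)$, consider the finite sums
\begin{equation}\label{eq:sums}
\sum_{z\in\Gamma}c(z)^{-1}b_z(z^{-1}g),\qquad b_z\in B_0\cup\{0\}.
\end{equation}
They form a thin set. Indeed, the $b_z$ are supported in a compact set $\Omega$, and each point lies in a bounded number of the sets $z\Omega$. On $z\Omega$, both $\mu$ and $\nu$ are $H_G(z)+O(1)$, and $\rho$ vanishes on $\ak_G$.

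\begin{proposition}\label{prop:central}
Let $B$ satisfy the hypothesis of Theorem~\ref{thm:thin}, and suppose that its elements are supported in a single almost central set. Then there are a large function $c$ and a bounded set $B_0\subseteq C_c^\infty(G)$ such that each $f\in B$ is equivalent to a sum \eqref{eq:sums}.
\end{proposition}

\begin{proof}
Choose $\theta\in C_c^\infty(\ak_G)$ whose translates by $H_G(\Gamma)$ sum to one, and put $f_z(g)=\theta(H_G(g))f(zg)$. Then $f(g)=\sum_zf_z(z^{-1}g)$, and the sum is finite. There is an $r$ such that $|\nu|\le r$ on the support of every $f_z$. By (S), $\hat f_z\in PW^r(G)$. We have
\[
\hat f_z(\tau,X)=\zeta_\tau(z)^{-1}\theta(X_G)\hat f(\tau,X+H_G(z)),\qquad(f_z)_G(\gamma)=\theta(H_G(\gamma))f_G(z\gamma).
\]

Suppose that the $\hat f$ form a bounded set. Let $q_0\le q_1\le\cdots$ be seminorms defining the topology of $PW^r(G)$. In the non-archimedean case, we restrict to the finitely many components that occur. By (W1),
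\[
\sup_{f\in B}q_k(\hat f_z)\ll_{k,N}w_N(H_G(z))^{-1}.
\]
Let $k(z)$ be the greatest integer $0\le k\le|H_G(z)|$ such that $w_k(H_G(z))q_k(\hat f_z)\le1$ for all $f\in B$, and put $k(z)=0$ if there is none. By (W3), $k(z)\to\infty$ as $z\to\infty$. Hence $c(z)=w_{k(z)}(H_G(z))$ is large, and the functions $c(z)\hat f_z$ form a bounded subset of $PW^r(G)$. By Lemma~\ref{lem:compactlift} and Theorem~\ref{thm:known}(3), each $c(z)f_z$ is equivalent to an element $b_z$ of a fixed bounded set $B_0$. We take $b_z=0$ when $f_z=0$.

If instead the $f_G$ form a bounded set, the same argument applies with $\Os^{[r]}(G)$ in place of $PW^r(G)$.
\end{proof}

\subsection{Proofs of the Paley--Wiener theorems}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We argue by induction on the number of simple roots. The hypothesis passes from $B$ to the constant terms $f^{(P_\alpha)}$. For the spectral hypothesis this is a matter of restriction. For the geometric one it follows from \eqref{eq:descent}, since the strongly $G$-regular elements are dense in each maximal torus of $M_\alpha$.

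By induction and Proposition~\ref{prop:glue}, there is a cutoff $\chi$ with almost central support such that $(1-\chi)f\sim f_1$ for each $f\in B$, with $f_1$ in a fixed thin set. If there are no simple roots, then $\chi=1$ and $f_1=0$. Since $\chi f\sim f-f_1$, Proposition~\ref{prop:continuity} shows that $\chi B$ again satisfies the hypothesis of the theorem. By Proposition~\ref{prop:central}, $\chi B$ is equivalent to a thin set. Hence so is $B$.
\end{proof}

Theorems~\ref{thm:PW} and~\ref{thm:orbital} are the cases \eqref{eq:scales} of the following result.

\begin{theorem}\label{thm:general}
Let $w$ be a scale for $G$.
\begin{enumerate}
\item The map $f\mapsto\hat f$ is a continuous open surjection $\Cc_w(G)\to\Ps_w(G)$. Every element of $\Ps_w(G)$ has a preimage supported in some $G[R]$.
\item For $f\in\Cc_w(G)$, the following are equivalent: $\hat f=0$; $f_G=0$; $f$ lies in the closed span in $\Cc_w(G)$ of the functions $h-h^x$ with $h\in C_c^\infty(G)$.
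\item If $F=\RR$, then $f\mapsto f_G$ maps $\Cc_w(G)$ onto $\Os_w(G)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\varphi\in\Ps_w(G)$. By (B1) we can write $\varphi=\sum_n2^{-n}\varphi_n$, where the $\varphi_n$ lie in $PW(G)$ and form a bounded sequence in $\Ps_w(G)$. By Theorem~\ref{thm:known}(2) and Theorem~\ref{thm:thin}, we have $\varphi_n=\hat f_n$ for a thin sequence $(f_n)$. The series $\sum_n2^{-n}f_n$ converges in $\Cc_w(G)$, and its sum is supported in some $G[R]$. By Proposition~\ref{prop:continuity}, its transform is $\varphi$. The map is open by the open mapping theorem for LF-spaces.

(2) The third condition implies the second, and the second implies the first, by Theorem~\ref{thm:known}(1). Suppose that $\hat f=0$, and choose test functions $f_n\to f$. Then $\hat f_n\to0$. By (B2), the sequence $(t_n\hat f_n)$ is bounded for some $t_n\to\infty$. Theorem~\ref{thm:thin} gives a thin sequence $g_n\sim t_nf_n$. The test functions $f_n-t_n^{-1}g_n$ are equivalent to $0$ and converge to $f$. The third condition now follows from Theorem~\ref{thm:known}(3).

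(3) Let $\phi\in\Os_w(G)$, and let $\theta\in C_c^\infty(\ak_0)$ equal one near $0$. By (O1), each $\theta(\eta/n)\phi$ is the orbital integral of a test function. Every maximal torus lies in some $G[R]$, so the proof of Lemma~\ref{lem:cutoff} bounds the derivatives of $\theta(\eta/n)$ along it, uniformly in $n$. By (W3), $\theta(\eta/n)\phi\to\phi$ in $\Os_w(G)$. We conclude as in (1), using the geometric case of Theorem~\ref{thm:thin}.
\end{proof}

\section{Endoscopic Transfer}\label{sec:transfer}

Let $H$ be as in Theorem~\ref{thm:transfer}, and let $\Delta$ be a transfer factor \cite{LS}, with the term $\Delta_{IV}$ omitted. A function $f'$ on $H$ is a transfer of $f$ if
\begin{equation}\label{eq:transfer}
(f')^H(\gamma')=\sum_\gamma\Delta(\gamma',\gamma)f_G(\gamma)
\end{equation}
for all strongly $G$-regular $\gamma'\in H$. We need the following known facts.
\begin{enumerate}
\item[(E1)] Every test function has a transfer that is a test function. See \cite{Wa,Ngo} for $p$-adic groups, \cite{Sh2,Bou} for real groups, and \cite[Ch.~I and IV]{MW}.
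\item[(E2)] Let $M'$ be a Levi subgroup of $H$, possibly $H$ itself. Suppose that some strongly $G$-regular element of $M'$ corresponds to an element of $G$. Then there is a standard parabolic subgroup $P=MN$ of $G$ such that $M'$ is an elliptic endoscopic group of $M$, with the induced $L$-embedding. For $\gamma'\in M'$ and suitably normalised transfer factors, the right side of \eqref{eq:transfer} equals the analogous sum for $M$, $M'$, and $f^{(P)}$. See \cite[I.3]{MW}.
\item[(E3)] If $H$ is elliptic, then $A_H=A_G$, and there is a character $\epsilon$ of $A_G$ with $\Delta(z\gamma',z\gamma)=\epsilon(z)\Delta(\gamma',\gamma)$ \cite[\S4.4]{LS}. It is unitary because the $L$-embedding is bounded.
\end{enumerate}
The transfers in (E1) of a bounded subset of $C_c^\infty(G)$ can be chosen in a bounded subset of $C_c^\infty(H)$. For non-archimedean $F$, this holds because bounded sets are finite-dimensional. For $F=\RR$, fix a compact set $\Omega\subseteq G$ and apply Lemma~\ref{lem:baire} to the space of smooth functions supported in $\Omega$. For $V_n$ one takes the space of pairs $(f,f')$ satisfying \eqref{eq:transfer}, with $\supp f\subseteq\Omega$ and $|\mu|\le n$ on $\supp f'$.

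To compare weights on the two groups, let $\tk$ be the real span of the cocharacters of a maximal torus of $G_{\bar F}$. Let $\widetilde W$ be the absolute Weyl group, and give $\tk$ a $\widetilde W$-invariant Euclidean norm. The spaces $\ak_0$ of $G$ and of $H$ embed in $\tk$, canonically up to $\widetilde W$, and we give them the induced norms. Their relative Weyl groups act through elements of $\widetilde W$. We call a sequence of functions on $\tk$ an \emph{absolute scale} if it satisfies the definition of a scale with $\widetilde W$ in place of $W$. It restricts to a scale for $G$ and for $H$. If $\gamma'$ corresponds to $\gamma$, then $\nu(\gamma')$ and $\nu(\gamma)$ are $\widetilde W$-conjugate, since both are conjugate to the vector $\chi\mapsto\log|\chi(\gamma)|$.

\begin{theorem}\label{thm:thintransfer}
Let $w$ be an absolute scale, and let $B\subseteq C_c^\infty(G)$ be bounded in $\Cc_w(G)$. There is a thin set of functions on $H$ that contains a transfer of each element of $B$. Consequently, every element of $\Cc_w(G)$ has a transfer in $\Cc_w(H)$.
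\end{theorem}

\begin{proof}
The second assertion follows from the first by (B1) and the continuity of orbital integrals. We prove the first by induction on $\dim G$. By Proposition~\ref{prop:continuity} and Theorem~\ref{thm:thin}, we may assume that $B$ is thin. For the same reason, each set $\{f^{(P)}:f\in B\}$ is equivalent to a thin set, so the induction hypothesis applies to it when $P\ne G$.

If no element of $H$ corresponds to an element of $G$, then $0$ is a transfer. Otherwise, if $H$ is not elliptic, we apply (E2) with $M'=H$ and use the induction hypothesis. So suppose that $H$ is elliptic.

Choose a transfer $f'\in C_c^\infty(H)$ of each $f\in B$. Let $P'=M'N'$ be a maximal standard parabolic subgroup of $H$. By \eqref{eq:descent} and (E2), either all the functions $(f')^{(P')}$ are stably equivalent to $0$, or they are transfers of the functions $f^{(P)}$. In the second case $P\ne G$, since $\dim A_M=\dim A_{M'}>\dim A_G$. By induction and the stable form of Proposition~\ref{prop:glue}, there is a cutoff $\chi'$ on $H$, with almost central support, such that the set of functions $(1-\chi')f'$ is stably equivalent to a thin set.

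The group $\widetilde W$ fixes $\ak_G=\ak_H$ pointwise. Hence the elements of $G$ that correspond to elements of $\supp\chi'$ form an almost central set. Choose a cutoff $\chi$ on $G$, with almost central support, that equals one on this set. By Lemma~\ref{lem:cutoff}, $\chi B$ is thin. By Propositions~\ref{prop:continuity} and~\ref{prop:central}, each $\chi f$ is equivalent to a sum \eqref{eq:sums}, with $c$ and $B_0$ independent of $f$. Choose transfers $b'_z$ of the $b_z$ in a bounded subset of $C_c^\infty(H)$, with $b'_z=0$ when $b_z=0$. By (E3), the function
\[
f''(y)=\sum_{z\in\Gamma}c(z)^{-1}\epsilon(z)\,b'_z(z^{-1}y)
\]
is a transfer of $\chi f$. These functions are sums of the form \eqref{eq:sums} for $H$, so they form a thin set. Thus the functions $\chi'f''$ form a thin set. By the choice of $\chi$, each $\chi'f''$ is stably equivalent to $\chi'f'$. Since $f'=(1-\chi')f'+\chi'f'$, this completes the induction.
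\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
For $p=0$, take $w_N(X)=e^{N|X|}$. For $p>0$, take
\[
w_N(X)=\exp\Big(\frac{2/p-1}{4}\sum_\beta|\beta(X)|\Big)(1+|X|)^N,
\]
where $\beta$ runs over the absolute roots of $G$. Then $\Cc_w(G)=\Cc^p(G)$. The roots of $H$ are among those of $G$, so $\Cc_w(H)\subseteq\Cc^p(H)$.
\end{proof}

\section{Exact Supports}\label{sec:support}

Let $F=\RR$, and let $C$ be as in Theorem~\ref{thm:support}. We must show that the transforms of the smooth functions supported in $\mu^{-1}(C)$ are the elements $\varphi\in PW(G)$ with $\varphi(\tau,X)=0$ for $X\notin C$. We say that such a $\varphi$ is supported in $C$. The condition is necessary, by (S) and \eqref{eq:newton}.

The $W$-average of an interior point of $C$ lies in $\ak_G$. After translating by a central element, we may therefore assume that $0$ is an interior point of $C$.

\begin{lemma}\label{lem:newtonsupport}
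Let $C'\subseteq\ak_0$ be closed, convex, and $W$-invariant. If $f\in C_c^\infty(G)$ and $\hat f$ is supported in $C'$, then $f_G(\gamma)=0$ whenever $\nu(\gamma)\notin C'$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is elliptic in a standard Levi subgroup $M$. Then $H_M(\gamma)\notin C'$. Choose $\theta\in C_c^\infty(\ak_M\setminus C')$ with $\theta(H_M(\gamma))=1$. The transform of $(\theta\circ H_M)f^{(P)}$ is $\theta(X_M)\hat f(\tau,X)$. It vanishes, because $X\in C'$ implies $X_M\in C'$. Now apply Theorem~\ref{thm:known}(3) to $M$ and use \eqref{eq:descent}.
\end{proof}

\begin{lemma}\label{lem:compress}
Let $B_0$ be a bounded subset of $C_c^\infty(G)$, and let $0<\varepsilon\le1/4$. Suppose that $b\in B_0$ and that $\hat b$ is supported in $(1-\varepsilon)C$. Then $b$ is equivalent to a smooth function supported in $\mu^{-1}(C)$ whose $C^k$ norm is $O(\varepsilon^{-a_k})$ for every $k$. The exponents $a_k$ and the implied constants are independent of $b$ and $\varepsilon$.
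\end{lemma}

\begin{proof}
In this proof, \emph{polynomial} means bounded by a fixed power of $\varepsilon^{-1}$. Let $\Omega$ be a compact semialgebraic set containing the supports of all elements of $B_0$.

Let $q:G\to\RR^d$ be the smooth class function whose coordinates are $H_G$ and the $c_{\alpha,j}$. The roots of a polynomial are H\"older continuous in its coefficients. So there is an $n$ such that $|\nu(g)-\nu(g')|\ll|q(g)-q(g')|^{1/n}$ on $\Omega$. Choose a smooth function $\theta$ on $\RR^d$ that equals one on $q(\Omega\cap\nu^{-1}((1-\varepsilon)C))$ and is supported within a small multiple of $\varepsilon^n$ of this set. Each of its derivatives may be taken to be polynomial. By Lemma~\ref{lem:newtonsupport}, the function $b_1=(\theta\circ q)b$ is equivalent to $b$. On its support we have $\nu\in(1-\varepsilon/2)C$.

Give each $r_\alpha$ a Euclidean norm for which $K$ acts orthogonally and $A_0$ acts symmetrically. Then $\log\|r_\alpha(g)\|=\varpi_\alpha(\mu(g))$. For $\delta>0$, consider the conditions
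\begin{equation}\label{eq:nearminimal}
\|r_\alpha(xgx^{-1})\|<(1+\delta)\spr r_\alpha(g)\qquad\text{for all simple }\alpha.
\end{equation}
They are open and semialgebraic in $(x,g,\delta)$. For each $g$ and $\delta$ they have a solution $x$. Indeed, the semisimple part of $g$ is a limit of conjugates of $g$, and it is conjugate to $k\exp\nu(g)$ for some $k\in K$. Put
\[
\Phi(\delta)=\sup_{g\in\Omega}\ \inf\big\{\|\Ad(x)\|+\|\Ad(x^{-1})\|:x\text{ satisfies \eqref{eq:nearminimal}}\big\}.
\]
This is finite by the compactness of $\Omega$. It is semialgebraic by the Tarski--Seidenberg theorem, so it grows at most like a power of $\delta^{-1}$ as $\delta\to0$.

Take $\delta$ to be a small multiple of $\varepsilon$. For each $g\in\supp b_1$ we obtain an $x$, with $\|\Ad(x^{\pm1})\|$ polynomial, such that $\mu(xgx^{-1})\in(1-\varepsilon/4)C$. By \eqref{eq:cartan}, there is a fixed $a$ such that $\mu(xg\exp(Z)x^{-1})\in C$ whenever $|Z|\le\varepsilon^a$. Using a partition of unity with polynomial derivatives, write $b_1$ as a sum of a polynomial number of functions, each supported in one of these neighbourhoods of a point $g$. Conjugate each summand by the corresponding $x$. The sum of the conjugates has the required properties.
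\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $\varphi\in PW(G)$ be supported in $C$. For $j\ge2$, put $\varepsilon_j=2^{-j}$. Choose a smooth $W$-invariant function $\theta_j$ on $\ak_0$ that equals one on $(1-2\varepsilon_j)C$, is supported in $(1-\varepsilon_j)C$, and has derivatives of order $k$ of size $O(\varepsilon_j^{-k})$. Put $\theta_1=0$ and $\varphi_j=(\theta_j-\theta_{j-1})\varphi$.

The support of $\varphi_j$ lies within distance $O(\varepsilon_j)$ of the complement of $C$. By Taylor's theorem, every seminorm of $\varphi_j$ is $O(\varepsilon_j^N)$ for every $N$. Thus $\varphi=\sum_j\varphi_j$. By the diagonal argument in the proof of Proposition~\ref{prop:central}, there are numbers $c_j\ge1$ such that $c_j\varepsilon_j^N\to\infty$ for every $N$ and $(c_j\varphi_j)$ is bounded.

By Lemma~\ref{lem:compactlift}, we have $c_j\varphi_j=\hat b_j$ for a bounded sequence $(b_j)$ in $C_c^\infty(G)$. Let $b_j'\sim b_j$ be the function given by Lemma~\ref{lem:compress} with $\varepsilon=\varepsilon_j$. The series $\sum_jc_j^{-1}b'_j$ converges in every $C^k$ norm. Its sum is supported in $\mu^{-1}(C)=K\exp(C)K$ and has transform $\varphi$.
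\end{proof}

\end{document}
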